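\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Monge-Amp\`ere equations with nonnegative right hand side]{Gradient estimate and failure of second order estimate for Monge-Amp\`ere equations with nonnegative right hand side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complex Monge-Amp\`ere equation on a compact K\"ahler manifold of dimension $n$, with a right hand side $f\ge0$ that may vanish in an arbitrary way. We prove that the gradient estimate holds for $f\in C^s$ when $s>n-2$ and fails when $s<n-2$, and we find the optimal H\"older exponent $(s+2)/n$ on both sides of this threshold. In particular every smooth $f\ge0$ has a $C^{1,\alpha}$ solution. In every dimension $n\ge4$ we construct a smooth $f\ge0$ whose solution has unbounded Laplacian, and we show that $\alpha$ must tend to zero as $n\to\infty$. We also construct such a counterexample for the real Monge-Amp\`ere equation when $n\ge 4$.
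\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and write $\omega_\varphi=\omega_0+\ddb\varphi$. Given $f\ge0$ with $\int_Mf\omega_0^n=\int_M\omega_0^n$, we consider the equation
\begin{equation}\label{MA}
\omega_\varphi^n=f\omega_0^n,\qquad \omega_\varphi\ge0,\qquad \sup_M\varphi=0.
\end{equation}
Yau \cite{Yau} proved that there is a smooth solution when $f$ is smooth and positive. Ko{\l}odziej \cite{K1} proved that there is a unique continuous solution when $f$ is bounded. The question is how regular this solution is in terms of $f$.

For positive $f$, Chen and Cheng \cite{CC} bounded $\nabla\varphi$ without differentiating $f$, under a square Dini condition on $\log f$. The Schauder estimate they asked for has since been proved by Li, Wang and Zheng \cite{LWZ}. These estimates depend on a positive lower bound for $f$. When $f$ has zeros, the main results known to us are the following.

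\begin{enumerate}
\item Ko{\l}odziej \cite{K2} proved that $\|\varphi\|_{C^\gamma}\le C$, where $\gamma>0$ and $C$ depend only on $(M,\omega_0)$ and $\sup f$. The exponent was improved in \cite{DDGHKZ}, and by \cite{Holder} any $\gamma<2/n$ is allowed.
\item B{\l}ocki \cite{B2} proved a gradient estimate when $f^{1/n}$ is Lipschitz. Guo, Phong and Tong \cite{GPT} proved one under an integral condition on $\nabla\log f$.
\item For the real equation, Guan \cite{G} and Guan, Trudinger and Wang \cite{GTW} proved $C^{1,1}$ estimates when $f^{1/(n-1)}\in C^{1,1}$. B{\l}ocki \cite{B1} obtained the corresponding Laplacian estimate for \eqref{MA}. The exponent $1/(n-1)$ is optimal by examples of Wang \cite{W} and Pli\'s \cite{P}. Guan needs only weaker, one-sided conditions, and he observed that they hold for every smooth $f\ge0$ when $n\le3$.
\end{enumerate}

For $n\ge4$, the hypotheses in (2) and (3) do not follow from any amount of smoothness of $f$. They already fail for $f=(\operatorname{Re}z_1)^2$. On the other hand, the right hand sides in \cite{W,P} have only finitely many derivatives. As far as we know, it has been open for $n\ge4$ whether a smooth $f\ge0$ gives a solution with bounded Laplacian, or even a Lipschitz solution. We answer both questions.

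\begin{thm}\label{T1}
There is an absolute constant $c>0$ such that the following holds with $\alpha_n=c/n^2$. Let $0<s\le n-2+n\alpha_n$ and put $\sigma=(s+2)/n$. Let $\varphi$ solve \eqref{MA} with $0\le f\in C^s(M)$.
\begin{itemize}
\item[(i)] For all $x\in M$ and $t>0$,
\begin{equation}\label{morrey}
\int_{B(x,t)}\omega_\varphi\wedge\omega_0^{n-1}\le Ct^{2n-2+\sigma}.
\end{equation}
Here $C$ depends only on $(M,\omega_0)$, $s$ and $\|f\|_{C^s}$.
\item[(ii)] If $s\ne n-2$, then $\|\varphi\|_{C^\sigma}\le C$, with the same dependence. If $s=n-2$, then $\varphi$ has modulus of continuity $Ct\log(1+1/t)$.
\item[(iii)] The exponent is optimal on every $(M,\omega_0)$: for each $\sigma'>\sigma$ there is $0\le f\in C^s(M)$ whose solution is not in $C^{\sigma'}$.
\end{itemize}
\end{thm}

\begin{cor}
The estimate $|\nabla\varphi|\le C$ holds for all nonnegative $f\in C^s$ if $s>n-2$, and fails if $s<n-2$. If $0\le f\in C^{n-1}$, then $\varphi\in C^{1,\alpha_n}$.
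\end{cor}

The next theorem shows that smoothness of $f$ gives no second order estimate. It also shows that $C^1$ is the best regularity on the H\"older scale that holds in all dimensions.

\begin{thm}\label{T2}
Let $(M,\omega_0)$ be any compact K\"ahler manifold of dimension $n$.
\begin{itemize}
\item[(i)] If $n\ge4$, there is $0\le f\in C^\infty(M)$ whose solution is smooth outside one point but is not in $C^{1,\alpha}$ for some $\alpha<1$. In particular $\Delta\varphi$ is unbounded.
\item[(ii)] For every $\alpha>0$ there is $n(\alpha)$ such that, if $n\ge n(\alpha)$, one can arrange $\varphi\notin C^{1,\alpha}$.
\end{itemize}
In both cases the measure $f\omega_0^n$ has a polynomial density in coordinates near the singular point.
\end{thm}

The second order estimate also fails for the real equation, starting from the first dimension not covered by \cite{G}.

\begin{thm}\label{T3}
Let $B$ be the unit ball of $\mathbb R^n$, $n\ge4$. There is $0\le f\in C^\infty(\overline B)$ such that the convex solution of
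\[
\det D^2u=f\ \text{ in }B,\qquad u=0\ \text{ on }\partial B
\]
is smooth outside the origin but is not in $C^{1,\alpha}$ for some $\alpha<1$.
\end{thm}

We now explain the ideas. Differentiating \eqref{MA} produces derivatives of $\log f$, which have no useful bound near the zeros of $f$. However, for any polynomial $P$ of one real variable, the Poisson-Jensen formula shows that $\log|P|$ is subharmonic for the \emph{half Laplacian}. This one-sided bound is independent of the coefficients and of the position of the zeros. In section 2 we extend it to an operator of order slightly above one, and to functions that are only close to polynomials.

In section 3 we apply the maximum principle to a truncated fractional Laplacian of the potential. Using concavity together with an integral operator is in the spirit of \cite{CS,CDV}. As in the regularization methods of Kiselman \cite{Ki} and Demailly \cite{D}, we let the radius of truncation vary holomorphically. This plays the role of the logarithm in the Laplacian estimate of Aubin and Yau. Maximizing over the radius also produces one large eigenvalue, which accounts for the exponent $(s+2)/n$.

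The counterexamples in sections 4 and 5 are anisotropically homogeneous, like those of \cite{W,P}. Those authors choose the solution and compute $f$. To make $f$ smooth we must instead prescribe a polynomial and solve a singular ordinary differential equation.

We do not decide whether $\varphi$ is Lipschitz when $s=n-2$, and we do not expect the value $\alpha_n=c/n^2$ to be optimal.

\begin{ques}
For $n\ge4$, what is the supremum of those $\alpha$ for which every smooth $f\ge0$ has a $C^{1,\alpha}$ solution?
\end{ques}

\section{An inequality in one variable}

\begin{lem}\label{L21}
There is an absolute constant $c'\in(0,1]$ such that $\tau=1+c'/n^2$ has the following property. Let $b_1,\dots,b_n\ge0$ be not all zero, and put $v(t)=\prod_j|1-b_j^2t^2|^{1/(2n)}$. Then
\[
\int_x^\infty\big(v(t)-1\big)t^{-1-\tau}dt>0\qquad\text{for all }x\ge0.
\]
\end{lem}

\begin{proof}
By scaling we may assume $b_1=\max_jb_j=1$. For $\tau$ near $1$ let
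\[
I_\tau(x)=\int_x^\infty\log|1-t^2|\,t^{-1-\tau}dt.
\]
The integrand is negative for $t<\sqrt2$ and positive for $t>\sqrt2$, and an integration by parts gives $I_1(0)=0$. Hence $I_1(x)>0$ for $x>0$, and
\[
I_\tau(x)\ge-\eta\quad\text{for all }x\ge 0,\qquad\text{where }\eta=|I_\tau(0)|\le C(\tau-1).
\]
The function $x^\tau I_\tau(x)=\int_1^\infty\log|1-x^2t^2|\,t^{-1-\tau}dt$ is continuous in $(x,\tau)$, and tends to infinity with $x$ uniformly in $\tau$. So there is an absolute $c_0>0$ with $I_\tau(x)\ge c_0x^{-\tau}$ for $x\ge1/2$ and $\tau$ near $1$. Now
\begin{equation}\label{logv}
\int_x^\infty\log v(t)\,t^{-1-\tau}dt=\frac1{2n}\sum_jb_j^\tau I_\tau(b_jx).
\end{equation}

Suppose $x\ge1/2$. The term $j=1$ of the sum is at least $c_0x^{-\tau}$. A negative term must have $b_jx<1/2$, so it is at least $-\eta x^{-\tau}$. Thus \eqref{logv} is positive if $n\eta<c_0$, and we conclude using $v-1\ge\log v$.

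Suppose $x<1/2$. Then \eqref{logv} is at least $-\eta/2$. On $[1/2,1]$ we have $v\le(3/4)^{1/(2n)}$, so $v-1-\log v\ge c_1/n^2$ there, with $c_1>0$ absolute. Since $v-1-\log v\ge0$ everywhere, the conclusion follows when $c'$ is small.
\end{proof}

We fix this $\tau$ until the end of section 3. Note that $1<\tau\le1+1/n$.

\begin{lem}\label{L22}
Let $0<s\le n-1$ and $\kappa=s/(n-1)$. Let $R>0$, and let $F\ge0$ be continuous on $[-R,R]$. Suppose that
\[
|F(t)-P(t)|\le(|t|/R)^s\qquad\text{on }[-R,R]
\]
for a real polynomial $P$ of degree at most $n-2$ with $P(0)=1$. Then for every $b\in\mathbb C$ with $|b|\le1$,
\begin{equation}\label{oneD}
\frac\tau2\int_{1\le|t|\le R}\big(F(t)\,|1+bt|^2\big)^{1/n}\,|t|^{-1-\tau}dt\ge1-CR^{-\kappa},
\end{equation}
where $C$ depends only on $n$ and $s$.
\end{lem}

\begin{proof}
Put
\[
G(t)=\big(F(t)F(-t)\,|1-b^2t^2|^2\big)^{1/(2n)}\quad\text{for }0\le t\le R,
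\]
and $G(t)=0$ for $t>R$. By the arithmetic-geometric mean inequality, the left side of \eqref{oneD} is at least $\tau\int_1^\infty G\,t^{-1-\tau}dt$.

Write $P=\prod_{j=1}^{n-2}(1-b_jt)$ with $b_j\in\mathbb C$. Set $b_{n-1}=b_n=b$ and $\rho=(\max_j|b_j|)^{-1}\in(0,\infty]$. We claim that for all $t\ge0$,
\begin{equation}\label{Glow}
G(t)\ge1-C\min\{1,(t/\rho)^2\}-C(t/R)^\kappa.
\end{equation}
If $t$ is less than a small multiple of $\min(\rho,R)$, this follows from $P(t)P(-t)=1+O(t^2/\rho^2)$ and $\kappa\le s$. Otherwise it follows from $G\ge0$.

If the lemma is false, there is a sequence of data, indexed by $i$, with
\begin{equation}\label{contra}
\tau\int_1^\infty(G_i-1)\,t^{-1-\tau}dt<-iR_i^{-\kappa}.
\end{equation}
The left side is at least $-1$, so $R_i\to\infty$. Since $\kappa\le1<\tau$, \eqref{Glow} shows that the left side is also at least $-C(\rho_i^{-\kappa}+R_i^{-\kappa})$. Hence $\rho_i/R_i\to0$. Passing to a subsequence, we may assume $\rho_i\to\rho_\infty\in[0,\infty]$.

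Suppose $\rho_\infty=0$. Since $|b|\le1$, the coefficients of $P_i$ are unbounded. Along a subsequence $G_i\to\infty$ almost everywhere, and Fatou's lemma contradicts \eqref{contra}.

Suppose $\rho_\infty>0$. We may assume $\rho_ib_{j,i}\to\beta_j$, where $\max_j|\beta_j|=1$. Since $\rho_i/R_i\to0$,
\[
G_i(\rho_it)\to\prod_j|1-\beta_j^2t^2|^{1/(2n)}\ge\prod_j\big|1-|\beta_j|^2t^2\big|^{1/(2n)}=:v(t).
\]
By \eqref{Glow}, the functions $G_i(\rho_it)-1+C(\rho_it/R_i)^\kappa$ are bounded below by $-C\min(1,t^2)$, which is integrable against $t^{-1-\tau}dt$. Fatou's lemma and Lemma \ref{L21} give
\[
\liminf_i\rho_i^\tau\int_1^\infty\big(G_i-1+C(t/R_i)^\kappa\big)t^{-1-\tau}dt\ge\int_{1/\rho_\infty}^\infty(v-1)t^{-1-\tau}dt>0.
\]
So for large $i$ the left side of \eqref{contra} is at least $-C'R_i^{-\kappa}$, a contradiction.
\end{proof}

\section{Estimate of the solution in $C^\sigma$}

In this section we prove points (i) and (ii) of Theorem \ref{T1}, with $\alpha_n=(\tau-1)/2$. Thus $\sigma<\tau$ and $s\le n-1$. Positive constants $c,C$ may depend on $(M,\omega_0)$, $s$ and $\|f\|_{C^s}$.

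Point (ii) follows from \eqref{morrey} by the usual estimates for the Newtonian potential of a measure, since $\varphi$ is bounded. So we only need to prove \eqref{morrey}. By \cite{K2}, we have $\|\varphi\|_{C^\gamma}\le C$ for some $0<\gamma<\min(\sigma,1)$.

We may assume that $f$ is smooth and positive, so that $\varphi$ is smooth by \cite{Yau}. Indeed, $f$ is a uniform limit of such densities, normalized and bounded in $C^s$. Their solutions converge uniformly to $\varphi$, by the $C^\gamma$ bound and uniqueness.

\subsection{A maximal function}
We need to bound
\[
\mathcal M(x)=\sup_{t>0}\ t^{2-2n-\sigma}\int_{B(x,t)}\omega_\varphi\wedge\omega_0^{n-1}.
\]
Since $\varphi$ is smooth, $\sup_M\mathcal M$ is finite.

Every point of $M$ is the center of a holomorphic chart containing $\overline B_4$ in which $\omega_0=\ddb\psi$ and $\Lambda^{-1}I\le(\psi_{i\bar j})\le\Lambda I$. The constant $\Lambda$ and the bounds for $\psi$ and its derivatives can be taken independent of the point.

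In such a chart, let $u$ be the regularized maximum of $\psi+\varphi$ and $K\log(|z|/3)$, where $K$ is a large controlled constant. Then $u$ extends to a smooth plurisubharmonic function on $\mathbb C^n$. It equals $\psi+\varphi$ on $B_2$ and $K\log(|z|/3)$ outside $B_4$, and
\begin{equation}\label{holder}
|u(z)-u(z')|\le C|z-z'|^\gamma\qquad\text{on }\mathbb C^n.
\end{equation}
Write $H=(u_{i\bar j})$. For $x\in\overline B_1$, let $D(x,t)$ be the mean value of $u-u(x)$ on the sphere of center $x$ and radius $t$. Then
\[
D(x,t)=\int_0^t\nu(x,t')\frac{dt'}{t'},\qquad \nu(x,t)=c_nt^{2-2n}\int_{B_t(x)}\tr H,
\]
and $\nu$ is nondecreasing in $t$ by Lelong's monotonicity formula.

Let $\mu$ be the probability measure on $\mathbb C^n$ whose density is a multiple of $|y|^{-2n-\tau}\mathbf 1_{\{|y|\ge1\}}$. Define
\[
\Phi(x,r)=\int\big(u(x+ry)-u(x)\big)d\mu(y)=\tau\int_1^\infty D(x,rt)\,t^{-1-\tau}dt.
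\]
The monotonicity of $\nu$ and $D$, together with \eqref{holder}, gives
\begin{equation}\label{nuPhi}
\nu(x,t)\le D(x,et)\le\Phi(x,et),\qquad \Phi(x,r)\le Cr^\gamma.
\end{equation}

\begin{lem}\label{L31}
There is a controlled constant $C_0$ such that for $x\in\overline B_1$,
\[
C_0^{-1}\mathcal M(x)\le\sup_{r>0}r^{-\sigma}\Phi(x,r)\le C_0\mathcal M(x).
\]
\end{lem}

\begin{proof}
Let $m(x)=1+\sup_{t\le1}t^{-\sigma}\nu(x,t)$. The total mass of $\omega_\varphi\wedge\omega_0^{n-1}$ is fixed, and Euclidean and geodesic balls with the same center are comparable. Hence $m(x)$ is comparable to $\mathcal M(x)$.

We have $D(x,t)\le Cm(x)t^\sigma$ for all $t$, where for $t\ge1$ we use \eqref{holder}. Since $\sigma<\tau$, it follows that $\Phi(x,r)\le Cm(x)r^\sigma$. The reverse bound follows from \eqref{nuPhi} and from $\Phi(x,5)\ge D(x,5)\ge1$, which holds when $K$ is large.
\end{proof}

Choose constants $B$ and $A$ by $e^B=4C_0^2$ and $A=\Lambda(B+1)$. Pick a point where $e^{-A\varphi}\mathcal M$ is at least half of its supremum, and work in the chart centered there. Put $\ell=A\varphi+B|z|^2$. On $B_2$ we have
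\begin{equation}\label{ell}
(\ell_{i\bar j})\le AH-I.
\end{equation}

Consider $e^{-\ell(x)}r^{-\sigma}\Phi(x,r)$ on $\overline B_1\times(0,\infty)$. It tends to zero uniformly as $r\to\infty$ by \eqref{nuPhi}. It also does so as $r\to0$, since $u$ is smooth and hence $\Phi=O(r^\tau)$. So it attains its maximum at some $(x_0,r)$. By Lemma \ref{L31} and the choice of $B$, its values for $|x|=1$ are at most half of its supremum for $x=0$. Thus $x_0\in B_1$.

From now on write
\[
\Phi_0=\Phi(x_0,r)=Nr^\sigma,\qquad H_0=H(x_0),\qquad f_0=\det H_0.
\]
By Lemma \ref{L31} we have $\sup_M\mathcal M\le CN$, so it suffices to bound $N$. We assume that $N$ is large. Since $N\le Cr^{\gamma-\sigma}$, both $r$ and $\Phi_0$ are then small.

\subsection{The inequality at the maximum point}
Let $a=-\frac2\sigma\partial\ell(x_0)\in\mathbb C^n$, and let $\lambda(x)=r\exp(a\cdot(x-x_0))$, where the dot is the bilinear product. Since $\mu$ is rotation invariant, maximality gives
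\[
\begin{split}
\int u\big(x+\lambda(x)y\big)d\mu(y)-u(x)&=\Phi(x,|\lambda(x)|)\\
&\le\Phi_0\exp\big(\ell(x)-\ell(x_0)+\sigma\operatorname{Re}\,a\cdot(x-x_0)\big),
\end{split}
\]
with equality at $x_0$. The exponent has zero gradient at $x_0$ by the choice of $a$.

The map $x\mapsto x+\lambda(x)y$ is holomorphic. Its differential at $x_0$ is
\[
J_y(\xi)=\xi+r(a\cdot\xi)y,\qquad \det J_y=1+r\,a\cdot y.
\]
We may differentiate twice under the integral, because $u=K\log(|z|/3)$ near infinity. Comparing complex Hessians at $x_0$ and using \eqref{ell}, we obtain the inequality of Hermitian forms
\begin{equation}\label{key}
\int J_y^*H(x_0+ry)J_y\,d\mu(y)+\Phi_0I\le(1+A\Phi_0)H_0.
\end{equation}

\begin{lem}\label{L32}
If $N$ is large, then $r|a|\le Cr^\gamma$ and $\tr H_0\ge cNr^{\sigma-2}$.
\end{lem}

\begin{proof}
The distributional gradient $\nabla\mu$ is a finite vector measure of total mass zero, and $\int|y|^\gamma\,d|\nabla\mu|<\infty$. By \eqref{holder}, the function $U(x)=\int u(x+ry)d\mu(y)$ therefore satisfies $|\nabla U|\le Cr^{\gamma-1}$. The first order condition in $x$ at $x_0$ reads
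\[
(1+A\Phi_0)\nabla\varphi=\nabla U-\nabla\psi-B\Phi_0\nabla|z|^2.
\]
Hence $|\nabla\varphi(x_0)|\le Cr^{\gamma-1}$, which proves the first assertion.

Write $\nu(t)=\nu(x_0,t)$. The first order condition in $r$ is
\[
\tau\int_1^\infty\nu(rt)\,t^{-1-\tau}dt=\sigma\Phi_0.
\]
By \eqref{nuPhi} and maximality in $r$, we have $\nu(rt)\le\Phi_0(et)^\sigma$. Since $\sigma<\tau$, there is a controlled $L\ge1$ such that the range $t\ge L$ contributes at most half of the integral. As $\nu$ is nondecreasing, we get $\nu(2Lr)\ge\nu(Lr)\ge\sigma\Phi_0/2$. Therefore
\[
c_n\int_{B_{2Lr}(x_0)\setminus B_{Lr}(x_0)}\tr H=(2Lr)^{2n-2}\nu(2Lr)-(Lr)^{2n-2}\nu(Lr)\ge c\,r^{2n-2}\Phi_0.
\]
For $|y|\le2L$ and $N$ large, the first assertion gives $\|J_y-I\|\le1/2$. Taking the trace of \eqref{key} and keeping only the region $L\le|y|\le2L$, we obtain $\tr H_0\ge c\Phi_0r^{-2}$.
\end{proof}

\subsection{Conclusion}
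Lemma \ref{L32} gives one large eigenvalue of $H_0$, so
\begin{equation}\label{inv}
\tr H_0^{-1}\ge c\Big(\frac{Nr^{\sigma-2}}{f_0}\Big)^{\frac1{n-1}}.
\end{equation}
Since $f_0\le C$ and $r\le1$, we have $\tr H_0^{-1}\ge2nA$ for large $N$. Since $n\sigma-2=s$, \eqref{inv} also gives
\[
\Phi_0\tr H_0^{-1}\ge cN^{\frac n{n-1}}(r^s/f_0)^{\frac1{n-1}}.
\]
Put $F(y)=\det H(x_0+ry)/f_0$. We take the trace of \eqref{key} with respect to $H_0$ and apply the arithmetic-geometric mean inequality. The term $nA\Phi_0$ is absorbed by half of $\Phi_0\tr H_0^{-1}$, and we get
\begin{equation}\label{upper}
\int\big(F(y)\,|1+r\,a\cdot y|^2\big)^{1/n}d\mu(y)\le1-cN^{\frac n{n-1}}\Big(\frac{r^s}{f_0}\Big)^{\frac1{n-1}}.
\end{equation}

We now bound the same integral from below. On $B_2$, the function $\det H=f\det(\psi_{i\bar j})$ is bounded in $C^s$. Let $\theta\in\mathbb C^n$ be a unit vector. By Taylor's formula there is a real polynomial $P_\theta$ of degree less than $s$, hence at most $n-2$, with $P_\theta(0)=1$ and
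\[
|F(t\theta)-P_\theta(t)|\le C_1|rt|^s/f_0\qquad\text{for }t\in\mathbb R,\ |rt|\le1.
\]
We may assume $C_1\ge f_0$. Define $R$ by $R^{-s}=C_1r^s/f_0$, so that $rR\le1$. Apply Lemma \ref{L22} with $b=r\,a\cdot\theta$, which satisfies $|b|\le1$ by Lemma \ref{L32}, and average over $\theta$. This gives
\[
\int\big(F(y)\,|1+r\,a\cdot y|^2\big)^{1/n}d\mu(y)\ge1-C\Big(\frac{r^s}{f_0}\Big)^{\frac1{n-1}}.
\]
Comparing with \eqref{upper}, we conclude that $N\le C$. This proves \eqref{morrey}. \qed

\section{Singular solutions with smooth right hand side}

The following standard gluing reduces the remaining statements about \eqref{MA} to local constructions.

\begin{lem}\label{L41}
Let $u$ be continuous and plurisubharmonic near $0\in\mathbb C^n$, and smooth outside $0$. Take coordinates $z$ centered at a point $o\in M$. Then there is a continuous $\omega_0$-plurisubharmonic function $\varphi$, smooth outside $o$, with $\omega_\varphi=\ddb u$ near $o$.
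\end{lem}

\begin{proof}
Let $\chi$ be a cut-off function equal to $1$ near $o$. For small $\eps>0$, the function $\varphi_0=\eps\chi\log|z|^2$ is $\omega_0$-plurisubharmonic. On a small ball around $o$, where $\omega_0=\ddb\psi$, replace $\varphi_0$ by the regularized maximum of $\varphi_0$ and $u-\psi-K$. For large $K$ this changes nothing near the boundary of the ball, and it equals $u-\psi-K$ near $o$.
\end{proof}

The measure $\omega_\varphi^n$ has no mass at $o$, because $\varphi$ is bounded. So, up to a constant, $\varphi$ solves \eqref{MA} with a density $f\ge0$ that is smooth outside $o$ and equals $\det(u_{i\bar j})/\det(\psi_{i\bar j})$ near $o$. Below we write $z=(z_1,z')\in\mathbb C\times\mathbb C^{n-1}$.

\begin{proof}[Proof of Theorem \ref{T1}(iii)]
Choose $\beta<1$ with $\sigma<2\beta<\sigma'$. For an integer $m\ge 1$ let $u=(|z_1|^2+|z'|^{2m})^\beta$. Then $u$ is plurisubharmonic and smooth outside $0$. It is not in $C^{\sigma'}$, since $u(z_1,0)=|z_1|^{2\beta}$.

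Under the dilations $(z_1,z')\mapsto(\lambda^mz_1,\lambda z')$, the function $\det(u_{i\bar j})$ is homogeneous of degree $d=m(2n\beta-2)-2(n-1)$. For large $m$ we have $d>ms$. Decompose $\det(u_{i\bar j})$ near $0$ by a partition of unity that is dyadic for these dilations. The $k$-th piece has $C^j$ norm $O(2^{-k(d-mj)})$ for every integer $j$, and hence $C^s$ norm $O(2^{-k(d-ms)})$. So the sum is in $C^s$, and Lemma \ref{L41} applies.
\end{proof}

\subsection{Reduction to a subsolution}
Let $g$ be a polynomial of degree $k$ with $g(0)=1$ and $g\ge0$ on $[0,\infty)$. Let $\beta$ be a rational number with $(k+1)/n<\beta<1$.

Call a function $p\ge0$ on $[0,\infty)$ \emph{admissible} if it is nondecreasing and bounded, $p(x)\le Cx$ for some $C$, and $np(\infty)>k+1$. For such $p$ define
\[
v_p(x)=\int_0^x\frac{p(t)}t\,dt,\qquad R_p(x)=\frac{\int_x^\infty g\,e^{-nv_p}dt}{\int_0^\infty g\,e^{-nv_p}dt},\qquad Tp=\beta\big(1-R_p^{\frac1{n-1}}\big).
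\]

\begin{lem}\label{L42}
Suppose there is an admissible $\underline p$ with $T\underline p\ge\underline p$. Then there is a continuous plurisubharmonic function $u$ on $\mathbb C^n$, smooth outside $0$, such that $\det(u_{i\bar j})$ is a polynomial and $u(z_1,0)=c|z_1|^{2\beta}$ with $c>0$.
\end{lem}

\begin{proof}
\emph{Step 1: a fixed point.} If $p_1\le p_2$, then $e^{-n(v_{p_2}-v_{p_1})}$ is nonincreasing, and hence $R_{p_2}\le R_{p_1}$. So $T$ preserves order.

Let $p_\delta=x/(x+\delta)$ and $\overline p=\min(\beta,p_\delta)$. For $0<\xi\le\beta/(1-\beta)$, as $\delta\to0$,
\[
1-R_{p_\delta}(\delta\xi)=\frac{\int_0^\xi g(\delta t)(1+t)^{-n}dt}{\int_0^\infty g(\delta t)(1+t)^{-n}dt}=(1+o(1))\big(1-(1+\xi)^{1-n}\big),
\]
uniformly in $\xi$. Here we used $k+1<n$. Thus on the set where $p_\delta\le\beta$ we have
\[
T\overline p\le Tp_\delta=(\beta+o(1))p_\delta\le\overline p.
\]
Elsewhere $T\overline p\le\beta=\overline p$. Since $\underline p\le\min(\beta,Cx)$, we also have $\underline p\le\overline p$ for small $\delta$.

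The iterates $T^j\underline p$ therefore increase and stay below $\overline p$. By dominated convergence, their limit $p$ is admissible and satisfies $Tp=p$. With $v=v_p$, this means
\begin{equation}\label{fixed}
(\beta-p(x))^{n-1}=c\int_x^\infty g\,e^{-nv}dt>0.
\end{equation}
By bootstrapping, $p$ and $v$ are smooth on $[0,\infty)$.

\emph{Step 2: the potential.} Since $\beta$ is rational, we can choose positive integers $m,j$ with $m(n\beta-k-1)=(n-1)j$. For $z'\ne0$ put
\[
u=|z'|^{2m\beta}e^{v(x)},\qquad x=|z_1|^2/|z'|^{2m}.
\]
Regard $u$ as a function of $t_1=\log|z_1|^2$ and $t_2=\log|z'|^2$. It is convex, since $p'\ge0$, and
\[
u_{t_2}=m(\beta-p)u>0,\qquad u_{t_1t_1}u_{t_2t_2}-u_{t_1t_2}^2=m^2\beta^2\,xp'\,u^2.
\]
So $u$ is plurisubharmonic. Differentiating \eqref{fixed} gives $(\beta-p)^{n-2}p'=c'g\,e^{-nv}$, and therefore
\[
\det(u_{i\bar j})=\frac{u_{t_2}^{n-2}\,(u_{t_1t_1}u_{t_2t_2}-u_{t_1t_2}^2)}{|z_1|^2|z'|^{2(n-1)}}=c''|z'|^{2(n-1)(j-1)+2mk}\,g\Big(\frac{|z_1|^2}{|z'|^{2m}}\Big).
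\]
This is a polynomial.

\emph{Step 3: smoothness on the axis $z'=0$.} Put $y=x^{-1/m}=|z'|^2|z_1|^{-2/m}$ and $w(y)=v(x)-\beta\log x$. Then $u=|z_1|^{2\beta}e^{w(y)}$ and $yw'=m(\beta-p)$. Since $p$ is admissible, \eqref{fixed} shows that $\beta-p$ decays like a power of $x$. So $w$ is continuous up to $y=0$.

Let $\tilde g(\eta)=\eta^kg(1/\eta)$, a polynomial with $\tilde g(0)>0$. A change of variables in \eqref{fixed} gives
\[
w'(y)=my^{j-1}\Big(cm\int_0^1t^{(n-1)j-1}\,\tilde g\big((ty)^m\big)\,e^{-nw(ty)}dt\Big)^{\frac1{n-1}}.
\]
The integral is positive near $y=0$, and it is $C^i$ whenever $w$ is. Hence $w$ is smooth up to $y=0$, and $u$ is smooth on $\mathbb C^n\setminus\{0\}$. By homogeneity $u$ extends continuously by $u(0)=0$, and the extension is plurisubharmonic.
\end{proof}

By Lemmas \ref{L41} and \ref{L42}, each such subsolution gives a smooth $f\ge0$ whose solution is not in $C^{1,\alpha}$ for any $\alpha>2\beta-1$. It remains to find subsolutions.

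\subsection{Proof of Theorem \ref{T2}(i)}
Take $g=(1-\delta x)^2$ with $\delta>0$ small, so that $k=2$. Consider the initial value problem
\begin{equation}\label{ivp}
(1-p)^{n-2}p'=g\,e^{-nv},\qquad xv'=p,\qquad p(0)=v(0)=0.
\end{equation}
In integrated form this is solved near $0$ by contraction in the norm $\sup|p/x|$. The solution depends continuously on $\delta$, and it continues as long as $p<1$. For $\delta=0$ it is $p=x/(1+x)$. Since $n\ge4$, we can fix $p_1\in(3/n,1)$ and $x_1$ such that $p(x_1)>p_1$ for all small $\delta$. As $p$ is nondecreasing, $e^{-nv}\le Cx^{-np_1}$ for $x\ge x_1$.

Let $Y=(1-p)^{n-1}=1-(n-1)\int_0^xg\,e^{-nv}dt$. We have the Pohozaev type identity
\[
pY=xg\,e^{-nv}-\int_0^xt\,g'(t)\,e^{-nv}dt,
\]
since both sides vanish at $0$ and have derivative $(1-np)g\,e^{-nv}$. On $[0,1/\delta]$ we have $g'\le0$, and on $[0,1]$ we have $-g'\ge\delta$. So the solution exists on $[0,1/\delta]$, and $Y(1/\delta)\ge c\delta$.

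Beyond $1/\delta$, the function $Y$ decreases by at most
\[
C\int_{1/\delta}^\infty\delta^2x^{2-np_1}dx=C'\delta^{np_1-1}=o(\delta).
\]
So for a fixed small $\delta$ the solution is global and admissible, and
\[
I:=(n-1)\int_0^\infty g\,e^{-nv}dt=1-Y(\infty)<1.
\]

The function $\phi(y)=1-(1-y)^{1/(n-1)}$ is convex on $[0,1]$ and vanishes at $0$. Therefore
\[
Tp=\beta\,\phi\Big(\frac{1-Y}I\Big)\ge\frac\beta I\,\phi(1-Y)=\frac\beta I\,p.
\]
Thus $p$ is a subsolution for every rational $\beta$ with $\max(I,3/n)<\beta<1$. The Laplacian of the resulting solution is unbounded, because $u_{1\bar1}(z_1,0)$ is. \qed

\subsection{Proof of Theorem \ref{T2}(ii)}
Fix a rational $\beta\in(1/2,1)$ with $2\beta<1+\alpha$. Fix $\eps\in(0,1/2)$ such that $\beta'=(1-\eps)\beta>1/2$. For large $n$, let $K$ be the largest odd integer with $2K\le\beta\eps n$. Define $g$ by the Jackson kernel:
\[
g(\sin^2\theta)=\Big(\frac{\sin K\theta}{K\sin\theta}\Big)^4.
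\]
Then $g$ is a polynomial of degree $k=2K-2$. Its roots lie in $(0,1)$, and its leading coefficient is $4^k/K^4$. With $c_0=(2/\pi)^4$ we have
\[
g\ge c_0\ \text{ on }[0,K^{-2}],\qquad g\le K^{-4}x^{-2}\ \text{ on }(0,1],\qquad g\le(4x)^k\ \text{ on }[1,\infty).
\]

Put $L=2e^2/c_0$, $x_1=LK^{-2}$ and $x_2=x_1(\eps n)^{1/\beta'}$. Since $\beta'>1/2$, we have $x_2\to0$ as $n\to\infty$. Define $p=\beta q/n$, where
\[
q=0\ \text{ on }[0,x_1),\qquad q=(x/x_1)^{\beta'}\ \text{ on }[x_1,x_2],\qquad q=\eps n\ \text{ on }[x_2,\infty).
\]
This function is admissible, because $np(\infty)\ge k+2$. We must show that $R_p\le(1-q/n)^{n-1}$. This is trivial on $[0,x_1)$. On $[x_2,\infty)$ it follows from the case $x=x_2$, since $R_p$ is decreasing.

Let $x\in[x_1,x_2]$ and write $v=v_p$. Then $nv(x)=(q-1)/(1-\eps)$, so
\[
e^{-nv(x)}\le e^2e^{-q/(1-\eps)}\le e^2(1-q/n)^{n-1}.
\]
For $t\ge1$ we have $nv(t)-nv(x)\ge(k+2)\log(t/x_2)$. Hence, for large $n$,
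\[
\int_x^\infty g\,e^{-nv}dt\le e^{-nv(x)}\Big(\frac1{LK^2}+4^kx_2^{k+2}\Big)\le\frac{2e^{-nv(x)}}{LK^2}.
\]
On the other hand $\int_0^\infty g\,e^{-nv}dt\ge c_0K^{-2}$, since $v=0$ on $[0,K^{-2}]$. By the choice of $L$, we get $R_p(x)\le(1-q/n)^{n-1}$. \qed

\section{The real Monge-Amp\`ere equation}

In this section we prove Theorem \ref{T3}. Write points of $\mathbb R^n$ as $(x,y)\in\mathbb R\times\mathbb R^{n-1}$. We will construct a convex function $u\ge0$, smooth outside $0$, such that $\det D^2u$ is a polynomial and $u(x,0)=c|x|^\gamma$ with $c>0$ and $1<\gamma<2$.

This is enough. For large $K$, the regularized maximum of $u$ and $K(x^2+|y|^2-1/4)$ is convex and smooth outside $0$. It equals $u$ near $0$ and is constant on $\partial B$. Its Monge-Amp\`ere measure has no atom at $0$, where $u$ will be differentiable.

\subsection{The ordinary differential equation}
For an even function $U$, let
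\[
u=|y|^{m\gamma}U(\xi),\quad \xi=x/|y|^m,\quad V=U',\quad W=\gamma U-\xi V,\quad h=\gamma-1/m.
\]
With $r=|y|$ we have $u_r=mr^{m\gamma-1}W$ and $\det D^2u=(u_r/r)^{n-2}(u_{xx}u_{rr}-u_{xr}^2)$. This gives
\[
\det D^2u=m^nr^{nm\gamma-2m-2(n-1)}\,W^{n-2}\big(hWV'-(\gamma-1)VW'\big).
\]
We solve
\begin{equation}\label{rode}
W^{n-2}\big(hWV'-(\gamma-1)VW'\big)=g(\xi):=1-\delta\xi^2+\delta^2\xi^4>0,
\end{equation}
with $V(0)=0$ and $W(0)=1$. If $m$ is an integer and $b=m(n\gamma-6)/(n-1)$ is a positive even integer, then
\[
\det D^2u=m^n|y|^{(n-1)(b-2)}\big(|y|^{4m}-\delta x^2|y|^{2m}+\delta^2x^4\big)
\]
is a polynomial.

For now we treat $(\gamma,1/m)$ as parameters near $(2,0)$, allowing $1/m=0$. Since $W'=(\gamma-1)V-\xi V'$, equation \eqref{rode} is equivalent to
\[
\big(hW+(\gamma-1)\xi V\big)V'=gW^{2-n}+(\gamma-1)^2V^2.
\]
As long as $W>0$ and $\xi>0$, we have $V,V'>0$ and $\xi U'<\gamma U$. So the solution is global unless $W$ tends to $0$ at a finite point. Put
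\[
q=\frac{(\gamma-1)\xi V}{hW+(\gamma-1)\xi V},\qquad Z=(\gamma-1)hVW^{n-1},\qquad \nu=\gamma-1+(n-1)h.
\]
Since $n\ge4$, the number $\nu$ is close to $2n-1\ge7$. Direct computation gives
\begin{equation}\label{VW}
\frac{\xi V'}V=(\gamma-1)\Big(q+(1-q)\frac{\xi g}Z\Big),\qquad \frac{\xi W'}W=hq\Big(1-\frac{\xi g}Z\Big).
\end{equation}
Consequently, with $E=Z-\xi g$,
\begin{equation}\label{ZE}
\xi Z'=\nu q(Z-\xi g)+(\gamma-1)\xi g,\qquad \xi E'=\nu qE-(2-\gamma)\xi g-\xi^2g'.
\end{equation}
Also by \eqref{VW},
\begin{equation}\label{qmono}
\xi\Big(\log\frac{\xi V}W\Big)'\ge1-(1-1/m)q\ge\frac1m.
\end{equation}
So $q$ is increasing. If $m$ is finite and the solution is global, then $q\to1$.

\subsection{Shooting}
We say that a solution is of \emph{type A} if there is a point $\xi_1$ with
\[
\nu q(\xi_1)>6,\qquad Z(\xi_1)>\nu\,\xi_1^6\int_{\xi_1}^\infty g\,\xi^{-6}d\xi.
\]
This is an open condition on the parameters. By \eqref{ZE}, such a solution satisfies $(\xi^{-6}Z)'\ge-\nu g\xi^{-6}$ for $\xi\ge\xi_1$. So $Z\ge c\xi^6$ there, and the solution is global.

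We say that a solution is of \emph{type B} if it is not global. At its endpoint we then have $Z\to0$ and $q\to1$. By \eqref{ZE}, $Z'\le-c<0$ near that point whenever $Z$ is small and $q$ is close to $1$. Since $q$ increases, type B is also an open condition.

First take $(\gamma,1/m)=(2,0)$. For $\delta=0$ the solution is $W=1$, $V=\xi/2$. Hence there is $\xi_0$ with $\nu q(\xi_0)>6$ for all small $\delta$. For $\delta>0$ we have $g'\le0$ on $[0,\xi_\delta]$, where $\xi_\delta=(2\delta)^{-1/2}$. By \eqref{ZE}, $E\ge0$ on this interval, so the solution exists there. Moreover $E(\xi_0)\ge c\delta$, and $\xi^{-6}E$ is nondecreasing on $[\xi_0,\xi_\delta]$. Therefore
\[
\xi_\delta^{-6}Z(\xi_\delta)\ge c\delta,\qquad\text{while}\qquad\int_{\xi_\delta}^\infty g\,\xi^{-6}d\xi=O(\delta^{5/2}).
\]
So the solution is of type A for some small $\delta=\delta_0>0$.

Now choose a rational $\gamma<2$ close to $2$, and a large integer $m$ for which $b$ is even, so that the solution with $\delta=\delta_0$ is still of type A. For these $\gamma$ and $m$, the solution with $\delta=0$ is of type B. Indeed, \eqref{ZE} gives $E<0$ for $\xi>0$. If the solution were global, then $q\to1$, and \eqref{ZE} would give $-E\ge c\xi^6$ for large $\xi$. This contradicts $E>-\xi$.

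By connectedness, there is $\delta\in(0,\delta_0)$ whose solution is of neither type. This solution is global and satisfies $Z\le C\xi^5$ for large $\xi$. We fix it. The function $u$ is then smooth with positive definite Hessian on $\{y\ne0\}$.

\subsection{Smoothness on the axis}
Put
\[
\zeta=\xi^{-2/m}=|y|^2|x|^{-2/m},\qquad w=\xi^{-\gamma}U,\qquad \Upsilon=\xi^{\gamma-6}W^{n-1},
\]
so that $u=|x|^\gamma w$. By \eqref{qmono}, $W/U\le\gamma W/(\xi V)\le C\xi^{-1/m}$ for $\xi\ge1$. Since $\xi w'/w=-W/U$, we get $w\to w_0>0$ and $\xi^{1-\gamma}V\to\gamma w_0$, both at a power rate. The bound $Z\le C\xi^5$ then shows that $\Upsilon$ is bounded.

Denote by a dot the derivative in $\log\xi$. By \eqref{VW},
\begin{gather*}
\dot\zeta=-\frac2m\zeta,\qquad \dot w=-\zeta^{b/2}\Upsilon^{\frac1{n-1}},\\
\dot\Upsilon=\big((n-1)hq+\gamma-6\big)\Upsilon-\frac{(n-1)q\,(\delta^2-\delta\zeta^m+\zeta^{2m})}{(\gamma-1)\,\xi^{1-\gamma}V}.
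\end{gather*}
In the last equation, the coefficient of $\Upsilon$ tends to $\nu-5>0$ and the fraction tends to a positive constant, both at a power rate. As $\Upsilon$ is bounded, it converges at a power rate to some $\Upsilon_0>0$.

We have $\xi^{-\gamma}W=\zeta^{b/2}\Upsilon^{1/(n-1)}$ and $\xi^{1-\gamma}V=\gamma w-\xi^{-\gamma}W$, and $q$ is a smooth function of these two quantities. Since $b$ is even, the three equations form a smooth autonomous system near the equilibrium $(0,w_0,\Upsilon_0)$. Its linearization is triangular, with eigenvalues $-2/m$, $0$ and $\nu-5$.

Our trajectory converges to this equilibrium exponentially in $\log\xi$. It therefore lies on the strong stable manifold, which is a smooth curve transverse to $\{\zeta=0\}$. Hence $w$ is a smooth function of $\zeta$ up to $\zeta=0$.

It follows that $u$ is smooth on $\mathbb R^n\setminus\{0\}$, with $u(x,0)=w_0|x|^\gamma$. By homogeneity, $0\le u\le C(|x|^\gamma+|y|^{m\gamma})$. So $u$ is differentiable at $0$, and it is convex on $\mathbb R^n$ by continuity. This proves Theorem \ref{T3}. \qed

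\end{document}
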